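\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\f}{\mathbf f}
\newcommand{\g}{\mathbf g}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\kk}{\mathbf k}
\newcommand{\ee}{\mathbf e}
\newcommand{\cc}{\mathbf c}
\newcommand{\D}{\mathbf D}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathbf F}
\newcommand{\U}{\mathbf U}
\newcommand{\V}{\mathbf V}
\newcommand{\W}{\mathbf W}
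\newcommand{\Y}{\mathbf Y}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Inviscid Limit with a Fixed Force]
{Loss of Compactness and Anomalous Dissipation in the Inviscid Limit of the
Navier-Stokes Equations with a Fixed Force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid limit of periodic solutions of the Navier-Stokes equations in
$\R^3$ when neither the initial datum nor the force depends on the viscosity $\mu$.
Chen and Glimm proved that a Kolmogorov-type bound on the energy spectrum makes a
subsequence converge strongly to a solution of the Euler equations.
We show that this conclusion is false without the hypothesis.
We construct one force, smooth in time and H\"older continuous in space with every
exponent below one, that acts on a fluid initially at rest so that, for every small
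$\mu$, a fixed amount of energy stays at wavenumbers $\mu^{-1/2+o(1)}$.
Hence no sequence of viscosities gives strong convergence.
The same solutions dissipate a fixed amount of energy for every small $\mu$, which
answers a question of Bru\`e and De Lellis.
A second, bounded force produces a weak inviscid limit that does not solve the Euler
equations. The unforced case remains open.
\end{abstract}

\maketitle

\section{Introduction}

The motion of an incompressible fluid with viscosity $\mu>0$ is governed by
\begin{equation}\label{ns}
\left\{\begin{aligned}
&\partial_t\uu+\nabla\cdot(\uu\otimes\uu)+\nabla p=\mu\Delta\uu+\f,\\
&\nabla\cdot\uu=0,\qquad \uu|_{t=0}=\uu_0,
\end{aligned}\right.
\end{equation}
with velocity $\uu$, pressure $p$, and external force $\f$. We take all functions to be
periodic in space, and write $\T^d=\R^d/(2\pi\Z)^d$ and $\|\cdot\|_r$ for the norm of
$L^r(\T^d)$. Throughout the paper, $\uu_0$ and $\f$ are independent of $\mu$.
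We recall the classical theory of Leray \cite{Leray}, Hopf \cite{Hopf}, and
Serrin \cite{Serrin}.

\begin{theorem}\label{thm:leray}
Let $\uu_0\in L^2(\T^3)$ be divergence-free and $\f\in L^2((0,T)\times\T^3)$.
Then \eqref{ns} has a Leray-Hopf solution, that is, a distributional solution
$\uu^\mu\in C([0,T];L^2_w)\cap L^2(0,T;H^1)$ with
$$
\frac12\|\uu^\mu(t)\|_2^2+\mu\int_0^t\|\nabla\uu^\mu\|_2^2\,ds
\le\frac12\|\uu_0\|_2^2+\int_0^t(\f,\uu^\mu)\,ds\qquad\mbox{for all }t\in[0,T].
$$
If one Leray-Hopf solution belongs to $L^4(0,T;L^6)$, then there is no other.
\end{theorem}

As $\mu\to0$, the energy inequality gives only weak compactness, and the limits are in
general known only to be measure-valued solutions in the sense of
DiPerna-Majda \cite{DM}. Chen and Glimm \cite[Theorem 5.1]{CG} showed that a weak form
of Kolmogorov's law for the energy spectrum \cite{Kolmogorov}, their
\textit{Assumption (K41w)}, yields strong compactness and hence a weak solution of the
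Euler equations. They proposed this as a conjectural framework for the existence theory.
The hypothesis has since been replaced by Besov bounds and by bounds on structure
functions in the inertial range; see Constantin-Vicol \cite{CV}, Drivas-Eyink \cite{DE},
and Drivas-Nguyen \cite{DN}, and also \cite{CG2} for compressible flow. All these results
assume some control of the small scales, uniformly in $\mu$.

The purpose of this paper is to decide whether such an assumption is needed in the
setting of \cite{CG}, where $\uu_0\in L^2$ and $\f\in L^2_{t,\x}$ are fixed. We prove that
it is. Let $P_{>N}$ be the projection onto the Fourier modes $|\kk|>N$.
In Theorem \ref{thm:main} we construct a force
$$
\f\in\bigcap_{\alpha<1}C^\infty([0,3];C^\alpha(\T^3)),\qquad \f=0\ \mbox{ for }t\ge2,
$$
such that the Leray-Hopf solutions with $\uu_0=0$ are unique and satisfy
\begin{align}
&\liminf_{\mu\to0}\ \inf_{2\le t\le3}\|P_{>\mu^{-a}}\,\uu^\mu(t)\|_2^2\ge\frac12
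\qquad\mbox{for every }a<\frac12,\label{osc}\\
&\liminf_{\mu\to0}\ \mu\int_0^2\|\nabla\uu^\mu\|_2^2\,dt\ge1.\label{diss}
\end{align}
The lower limits are taken over all viscosities. Thus \eqref{osc} excludes strong
convergence along \emph{every} sequence $\mu\to0$. In Theorem \ref{thm:weak} we show that
the other conclusion of \cite{CG} can fail as well: for a fixed bounded force and
$\uu_0=0$, a sequence of Leray-Hopf solutions converges weakly to a field that is not a
solution of the Euler equations.

The closest earlier work allows the data or the force to vary with $\mu$. DiPerna and
Majda \cite{DM} obtained persistent oscillations from oscillating initial data.
Bru\`e and De Lellis \cite{BD} proved anomalous dissipation along a sequence of
viscosities, with forces $\f^\mu$ bounded in $C_tC^\alpha_\x$ for all $\alpha<1$.
They asked whether one force in this class can serve for all the viscosities
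\cite[Question 2.1]{BD}, and \eqref{diss} gives a positive answer. Refinements of their
example appear in \cite{BCCDS,Ch,CP,JS,Li}. In particular, Cheskidov \cite{Ch} found
limits that lose energy without viscous dissipation. The forces in all these papers
depend on $\mu$. To our knowledge, neither loss of compactness nor anomalous
dissipation was known for a fixed datum and a fixed force in $L^2_{t,\x}$; see the
discussion after \cite[Open Question 1]{BCCDS}. We do not obtain the Onsager-critical
velocity bounds that are also requested there.

As in \cite{DM,JY,BD}, our main example is independent of $x_3$. The vertical velocity is
then a passive scalar, which a planar flow $\V$ stirs at finer and finer scales. We
compare the viscous and inviscid scalars as in Drivas-Elgindi-Iyer-Jeong \cite{DEIJ}.
Earlier constructions put the term $-\mu\Delta\V$ into the force. If it is left out, then
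each stage of the stirring leaves behind a viscous residue, which the later, unstable
stages may amplify exponentially. Two ideas overcome this.
First, we stir with circular Couette flows in many small annuli. These flows are steady
for the Euler equations and also harmonic. Their residue therefore stays near the edges
of the annuli, up to Gaussian tails, and we place all later stages away from these edges.
Second, we run several cascades side by side, with staggered scales. For each $\mu$, one
of them dissipates its scalar, while viscosity stops another one just before its scalar
reaches the dissipative scale.

Both of our examples need a force that is rough in space. We do not settle the case
$\f=0$.

\section{The Kolmogorov Hypothesis and Two Energy Estimates}

The hypothesis of \cite{CG} concerns the Fourier coefficients of the velocity.

\medskip
{\bf Assumption (K41w):} {\it There are $\beta>0$, $k_*$, and $C_T$, independent of
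$\mu$, such that}
$$
|\kk|^{3+\beta}\int_0^T|\widehat{\uu^\mu}(t,\kk)|^2dt\le C_T\qquad\mbox{\it for }|\kk|\ge k_*.
$$

\noindent
It implies $\int_0^T\|P_{>N}\uu^\mu\|_2^2\,dt\le CN^{-\beta}$ for $N\ge k_*$. It is
therefore incompatible with \eqref{osc}, for any $\beta$ and along any sequence of
viscosities.

We use two standard tools. The first is the relative energy inequality. Let $\uu$ be a
Leray-Hopf solution of \eqref{ns} on $\T^2$ or $\T^3$, and let $\U$ be a smooth solution
with the same viscosity and datum, but with force $\F$. Then $\ww=\uu-\U$ satisfies
\begin{equation}\label{rel}
\frac12\|\ww(t)\|_2^2+\mu\int_0^t\|\nabla\ww\|_2^2\,ds
\le\int_0^t\big(\|\nabla\U\|_\infty\|\ww\|_2^2+(\f-\F,\ww)\big)\,ds.
\end{equation}
The second is the commutator estimate of DiPerna-Lions \cite{DL}. Let $\eta_\delta\ge0$
be a standard mollifier on $\T^2$, supported in the disc of radius $\delta$.

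\begin{lemma}\label{lem:comm}
Let $\vv\in L^2(s,t;H^1(\T^2))$ be divergence-free. Let $\varphi\in L^2(s,t;H^1)$, with
$|\varphi|\le1$, solve $\partial_t\varphi+\vv\cdot\nabla\varphi=\mu\Delta\varphi+F$, where
$F\in L^1(s,t;L^2)$. If an open set $U$ contains the $2\delta$-neighborhood of the
support of $\varphi$ at all times, then
$$
\Big|\|\eta_\delta*\varphi(t)\|_2^2-\|\eta_\delta*\varphi(s)\|_2^2
+2\mu\int_s^t\|\nabla\eta_\delta*\varphi\|_2^2\Big|
\le C\int_s^t\big(\|\nabla\vv\|_{L^1(U)}+\|F\|_1\big),
$$
with $C$ independent of $\delta$ and $\mu$.
\end{lemma}

\begin{proof}
The function $\eta_\delta*\varphi$ solves the same equation with the source
$$
\eta_\delta*F+\int\varphi(\x-\y)\big(\vv(\x)-\vv(\x-\y)\big)\cdot\nabla\eta_\delta(\y)\,d\y.
$$
The $L^1$ norm of the last term is at most $C\|\nabla\vv\|_{L^1(U)}$. Multiply the
equation by $\eta_\delta*\varphi$, which is bounded by $1$, and integrate.
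\end{proof}

\section{Construction of the Force, Independent of the Viscosity}

In Sections 3--6 we write $\x=(x_1,x_2)\in\T^2$. Fix $\gamma\in C_c^\infty((0,1))$ with
$\gamma\ge0$ and $\int\gamma=1$. We take $\uu_0=0$ and
\begin{equation}\label{force}
\f=\big(\g(t,\x),\,\gamma(t)\theta_0(\x)\big),
\end{equation}
where $\theta_0$ is smooth and $|\theta_0|\le1$. The planar force $\g$ will be bounded,
divergence-free, of zero mean, smooth for $t<2$, and zero for $t\ge2$. Let $(\vv,\theta)$
solve
\begin{equation}\label{planar}
\left\{\begin{aligned}
&\partial_t\vv+\vv\cdot\nabla\vv+\nabla p=\mu\Delta\vv+\g,\qquad\nabla\cdot\vv=0,\\
&\partial_t\theta+\vv\cdot\nabla\theta=\mu\Delta\theta+\gamma(t)\theta_0,
\end{aligned}\right.
\end{equation}
with zero initial data. By the two-dimensional theory, $\vv\in C([0,3];H^1)$ has zero
mean and is smooth for $t\ne2$. Moreover,
\begin{equation}\label{thetabd}
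|\theta|\le1,\qquad\mu\int_0^3\|\nabla\theta\|_2^2\,dt\le C.
\end{equation}
By Theorem \ref{thm:leray}, $\uu^\mu=(\vv,\theta)$ is the only Leray-Hopf solution of
\eqref{ns}.

\medskip
{\bf Scales.} Set
$$
m=12,\qquad\ell_k=e^{-k^3},\qquad q_k=e^{3k^2},\qquad\kappa_k=e^{\sqrt k},\qquad\e_k=k^{-2}.
$$
We write $A\lesssim B$ if $A\le e^{o(k^2)}B$ as $k\to\infty$, and $A\approx B$ if
$A\lesssim B\lesssim A$. The symbol $\Gamma_k$ stands for $e^{C\log^2k}$, with an absolute
constant $C$ that may change from line to line. For each fixed integer $j$,
$$
\ell_{k+j}\approx q_k^{-j}\ell_k,\qquad q_{k+j}\approx q_k,\qquad
\kappa_k\approx\Gamma_k\approx1,\qquad\sum_k\Gamma_k\kappa_k^{-1/2}<\infty.
$$

\begin{lemma}\label{lem:pack}
For large $k$, the unit square contains finitely many non-overlapping discs, of radii at
least $1/\Gamma_k$, with total area at least $1-\e_k$.
\end{lemma}

\begin{proof}
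Let $s=\e_k/C_0$, and let $O_0$ be the open unit square. To obtain $O_j$, remove from
$O_{j-1}$ the closed inscribed discs of all the open squares of the grid $s^j\Z^2$ that lie
in $O_{j-1}$. The discs removed earlier do not overlap and have diameters at least
$s^{j-1}$. Hence the $\sqrt2s^j$-neighborhood of $\partial O_{j-1}$ has area at most
$Cs$, and $|O_j|\le(1-\pi/4)|O_{j-1}|+Cs$. If $C_0$ is large, then $|O_j|\le\e_k$ for some
$j\le C\log k$.
\end{proof}

{\bf Steps and twists.} Choose $2m=24$ closed unit squares $Q_1,\dots,Q_{2m}\subset\T^2$
at mutual distances at least $1/4$; this is possible since $5\cdot\frac54<2\pi$. Let
$Q_i'\subset Q_i$ be the concentric square of area $1-10^{-3}$.

The stirring consists of \emph{steps} $k\ge k_0$, where the large integer $k_0$ will be
fixed in Section 4. Step $k$ takes place in the square $Q_i$ with $i\equiv k$; all such
congruences are modulo $2m$. Each step consists of two \emph{twists}. A twist has an
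input length $R$, an output length $R'$, and a parameter $N\ge1$:
$$
\begin{array}{llll}
\mbox{first twist:}&R=\ell_{k-m},&R'=\ell_k,&N=R/(\kappa_kR');\\[2pt]
\mbox{second twist:}&R=\ell_k,&R'=\ell_{k+m},&N=1.
\end{array}
$$
The output length of a twist is the input length of the next twist in the same square.
Put $w=R/N$ and $b=\kappa_kR/(NR')$. For both twists,
\begin{equation}\label{param}
bN=\kappa_kR/R'\approx q_k^m,\qquad\ell_k\le w\le\kappa_k\ell_k,\qquad R'\le w/\kappa_k.
\end{equation}

Each twist acts on a family of non-overlapping squares of side $R$, its \emph{cells},
which are defined inductively below. In each cell we place a scaled copy of the packing
of Lemma \ref{lem:pack}. This gives the \emph{discs} of the twist, with radii
$\rho\in[R/\Gamma_k,R]$.

Write $\e=\e_k$. Let $0\le h\le1$ be smooth, supported in $[\e/2,1-\e/2]$, and equal to
$1$ on $[\e,1-\e]$. Let $Z$ be smooth, odd, and $1$-periodic, with $|Z|\le1$ and $Z(s)=s$
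for $|s|\le\frac12-\e$. We may assume that $|h^{(j)}|+|Z^{(j)}|\le C_j\e^{-j}$. For a disc
$B$ with center $\cc$ and radius $\rho$, put $r=|\x-\cc|$ and define
\begin{equation}\label{DB}
\D_B(\x)=\Omega(r)(\x-\cc)^\perp,\qquad\Omega(r)=b\,h(r/\rho)\,Z(N\rho^2/r^2).
\end{equation}
The \emph{core} of $B$ is the union of annuli
$$
B^\circ=\Big\{2\e\le r/\rho\le1-2\e,\quad\dist(N\rho^2/r^2,\Z)\le\tfrac12-2\e\Big\}.
$$
On each component of the larger set obtained by replacing $2\e$ with $\e$, we have
\begin{equation}\label{couette}
\Omega(r)=bN\rho^2/r^2-\mathrm{const},\qquad\mbox{and hence}\qquad\Delta\D_B=0.
\end{equation}
Since the $r$-derivative of $N\rho^2/r^2$ is at most $\Gamma_k/w$ in absolute value for
$r\ge\e\rho/2$, it follows that
\begin{equation}\label{margin}
\dist\big(\supp\Delta\D_B,\ B^\circ\cup(\R^2\setminus B)\big)\ge\ell_k/\Gamma_k.
\end{equation}

The cells of the very first twist in $Q_i$ are the squares of the grid $R\Z^2$ that lie in
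$Q_i'$. Given the discs of one twist, the cells of the next twist in $Q_i$ are the squares
of the grid $R'\Z^2$ that lie in their cores.

Little area is lost in this process. In the variable $s=\rho^2/r^2\ge1$, the area element
is $\pi\rho^2s^{-2}ds$, so that $|B\setminus B^\circ|\le C\e_k|B|$. The boundary of
$B^\circ$ consists of at most $CN\e^{-2}$ circles, and its $\sqrt2R'$-neighborhood has
area at most $\Gamma_k(R'/w)|B|$. Thus, by \eqref{param}, the total area of the cells drops
by at most $C\e_k+\Gamma_k/\kappa_k$ from one twist to the next. This is summable. If $k_0$
is large, then
\begin{equation}\label{area}
\mbox{the cells of every twist in $Q_i$ have total area at least }1-\tfrac1{400}.
\end{equation}

{\bf The force.} Put
$$
t_k=2-1/k,\qquad\tau_k=q_k^{-5},\qquad s_k=t_k+2\tau_k.
$$
For a disc $B$ of the first twist of step $k$, let
$\gamma_B(t)=\tau_k^{-1}\gamma((t-t_k)/\tau_k)$. For a disc of the second twist, replace
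$t_k$ with $t_k+\tau_k$. Define
$$
\V=\sum_B\gamma_B(t)\D_B(\x),\qquad\g=\partial_t\V.
$$
Step $k$ is thus active on $[t_k,s_k]$, and $\V=0$ on the \emph{pause} $[s_k,t_{k+1}]$.
Finally, fix $\psi_i\in C_c^\infty(\operatorname{int}Q_i)$ with $0\le\psi_i\le1$ and
$\psi_i=1$ on $Q_i'$. Let $\theta_0$ vanish outside the squares $Q_i$, and set
$$
\theta_0=\psi_i(\x)\sin(\kappa_kx_1/\ell_{k-m})\quad\mbox{on }Q_i,
\qquad\mbox{where $k$ is the first step in $Q_i$.}
$$

\begin{proposition}\label{prop:force}
For a disc $B$ of step $k$, we have $\D_B=\nabla^\perp\Psi_B$, where $\Psi_B$ is radial
and supported in $B$, and
\begin{equation}\label{Dbd}
\|\Psi_B\|_\infty\lesssim q_k^m\ell_k^2,\qquad
\|\nabla^j\D_B\|_\infty\lesssim q_k^m\ell_k^{1-j}\quad(0\le j\le3).
\end{equation}
The force \eqref{force} is divergence-free and belongs to $C^\infty([0,3];C^\alpha)$ for
every $\alpha<1$.
\end{proposition}

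\begin{proof}
Differentiating \eqref{DB} gives $|\nabla^j\D_B|\le\Gamma_kbRw^{-j}$, and
$bR=bNw\approx q_k^m\ell_k$. Take $\Psi_B(r)=-\int_r^\infty s\,\Omega(s)\,ds$. Since $Z$ has
a bounded primitive, an integration by parts gives $|\Psi_B|\le Cb\rho^2/N\le CbRw$. This
proves \eqref{Dbd}. By interpolation, on $[t_k,t_{k+1}]$,
$$
\|\partial_t^j\g\|_{C^\alpha}\lesssim\tau_k^{-j-2}q_k^m\ell_k^{1-\alpha}.
$$
For fixed $j$ and $\alpha<1$, the right side tends to zero as $k\to\infty$.
\end{proof}

\section{Mixing of the Vertical Velocity at Zero Viscosity}

We now describe the effect of $\V$ on a scalar that does not diffuse. For $t<2$, let
$\Theta_i$ solve
$$
\partial_t\Theta_i+\V\cdot\nabla\Theta_i=\gamma(t)\theta_0\mathbf 1_{Q_i},\qquad\Theta_i(0)=0.
$$
This function is smooth, supported in $Q_i$, and bounded by $1$. The next proposition says
that, after step $k$, it oscillates at the scale $\ell_{k+m}$.

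\begin{proposition}\label{prop:mix}
If $k_0$ is large enough, then the following holds for all large $k$, with $i\equiv k$ and
$\delta_k=q_k^{1/2}\ell_{k+m}$:
\begin{align}
&\|\nabla\Theta_i(t)\|_\infty\lesssim1/\ell_{k+m}\qquad\mbox{for }t\le t_{k+2m},\label{lip}\\
&\|\Theta_i(s_k)\|_2\ge\tfrac23,\qquad
\|\eta_{\delta_k}*\Theta_i(s_k)\|_2\le\tfrac1{10}.\label{mix}
\end{align}
\end{proposition}

\begin{proof}
{\it 1. The gradient.} During a twist, each circle about the center of a disc is rotated
through an angle that goes from $0$ to $\Omega(r)$. These maps and their inverses have
Lipschitz constants at most $1+\sup r|\Omega'|\le\Gamma_k\kappa_kR/R'$. Before the first
twist in $Q_i$, we have $|\nabla\Theta_i|\le2\kappa_k/R$. Multiplying these bounds, we find
for every twist of step $k$ that
\begin{equation}\label{Mk}
|\nabla\Theta_i|\le M_k/R\ \mbox{ before it},\qquad
|\nabla\Theta_i|\le M_k/R'\ \mbox{ until the next twist in }Q_i.
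\end{equation}
Here $M_k=e^{Ck^{3/2}}\approx1$, with $C$ independent of $k_0$. This proves \eqref{lip}.

\smallskip
{\it 2. Plane waves.} Let $H$ be $2\pi$-periodic, with $|H|\le1$ and mean $\bar H$, and let
$\xi\in\R^2$. The mean of $H(\xi\cdot\x)$ over a square of side $R$ differs from $\bar H$
by at most $C(|\xi|R)^{-1}$. Its mean over a circle of radius $r$ differs from $\bar H$ by
at most $C(|\xi|r)^{-1/2}$. Both facts hold because $H-\bar H$ has a bounded primitive. For
the second, write the integrand as $H(c+|\xi|r\cos s)$, discard the set where
$|\sin s|\le(|\xi|r)^{-1/2}$, and integrate by parts on the rest.

We say that a twist of step $k$ has \emph{defect at most $d$} if, for each of its cells
$E$, there are such $H$ and $\xi$ with
$$
|\xi|R\ge\kappa_k/2,\qquad\sup_E|\Theta_i-H(\xi\cdot\x)|+|\bar H|\le d
$$
at the start of the twist. The first twist in $Q_i$ has defect zero. We claim that the
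defect increases by at most $\Gamma_k\kappa_k^{-1/2}$ from one twist to the next.

Let $\Theta^-$ and $\Theta^+$ be the values of $\Theta_i$ before and after a twist with
defect at most $d$. Let $E'$ be a cell of the next twist, so that $E'\subset B^\circ$ for
one disc $B$. In polar coordinates about the center of $B$,
$$
\Theta^+(r,\vartheta)=\Theta^-(r,\phi),\qquad\phi=\vartheta-\Omega(r).
$$
Fix $\x_0\in E'$, with radial coordinate $r_0\ge R/\Gamma_k$, and put
$H_0(s)=\Theta^-(r_0,s)$. The mean $\bar H_0$ is the mean of $\Theta^-$ over a circle of
radius $r_0$ inside one cell of the present twist. Therefore,
$$
|\bar H_0|\le d+\Gamma_k\kappa_k^{-1/2}.
$$
By \eqref{Mk}, we have $|H_0'|\le M_k$, and $|\Theta^+-H_0(\phi)|\le CM_kR'/R$ on $E'$. By
\eqref{couette}, $|\nabla^2\phi|\le\Gamma_kbN/R^2$ on $E'$. With $\xi=\nabla\phi(\x_0)$, it
follows that
$$
\sup_{E'}\big|\Theta^+-H_0\big(\phi(\x_0)+\xi\cdot(\x-\x_0)\big)\big|
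\le M_k\Gamma_k\kappa_kR'/R\le\kappa_k^{-1/2}.
$$
The last inequality holds for $k$ above a threshold independent of $k_0$, since
$R'/R\approx q_k^{-m}$. Also,
$$
|\xi|\ge|\Omega'(r_0)|\ge bN/R=\kappa_k/R'\ge\kappa_{k+2m}/(2R').
$$
This proves the claim.

\smallskip
{\it 3. Conclusion.} Since $\sum\Gamma_k\kappa_k^{-1/2}<\infty$, we can fix $k_0$ so large
that \eqref{area} holds and that, at the start of every twist, the mean of $\Theta_i$ over
each cell is at most $1/50$ in absolute value. We may also assume that
$\|\theta_0\|_{L^2(Q_i)}\ge2/3$. This norm is preserved by the flow, which gives the first
bound in \eqref{mix}.

Let $G$ be the union of the cells of the first twist of step $k+2m$. These cells have side
$\ell_{k+m}=q_k^{-1/2}\delta_k$, and $\Theta_i$ does not change on $[s_k,t_{k+2m}]$. Hence
$$
\|\eta_{\delta_k}*(\Theta_i(s_k)\mathbf 1_G)\|_\infty\le\tfrac1{50}+Cq_k^{-1/2}.
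$$
This convolution is supported in a set of area $1+o(1)$. The remaining part of
$\Theta_i(s_k)$ has $L^2$ norm at most $|Q_i\setminus G|^{1/2}\le1/20$. The second bound in
\eqref{mix} follows.
\end{proof}

\section{Estimates of the Horizontal Velocity for All Small Viscosities}

The force is now fixed. Given a small $\mu>0$, define $n$ by
$$
\ell_{n+1}^2<\mu\le\ell_n^2,
$$
and put
$$
q=q_n,\qquad K=n-10,\qquad J=n-13,\qquad t_*=t_{K+1}.
$$
In this section and the next, $\lesssim$ and $o(1)$ refer to $n\to\infty$, uniformly for
such $\mu$. Note that $q=\mu^{-o(1)}$ and $\log(1/\mu)\lesssim1$.
The output scales of steps $K$ and $J$ are
$$
\ell_{K+m}=\ell_{n+2}\lesssim q^{-1}\sqrt\mu,\qquad
\ell_{J+m}=\ell_{n-1}\gtrsim q\sqrt\mu.
$$
Step $K$ will produce the dissipation, and step $J$ the oscillation. In all sums and maxima
over $k$ below, the term whose index is closest to $n$ dominates, up to a factor
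$\lesssim1$.

We first show that the steps up to $K$ are carried out almost exactly.

\begin{proposition}\label{prop:early}
On $[0,t_*]$ we have $\vv=\V+\Y+\E$, where $\Y$ is supported in $\bigcup_iQ_i$ and
\begin{align}
&\|\nabla\Y(t)\|_\infty\lesssim q^{-8},\label{Y1}\\
&\|\Y(t)\|_{L^\infty(Q_i)}\lesssim\mu/\ell_{k+m}\qquad
\mbox{if }i\equiv k,\ k\le K,\ t\le t_{k+2m},\label{Y2}\\
&\sup_{t\le t_*}\|\E(t)\|_2+\|\nabla\E\|_{L^2((0,t_*)\times\T^2)}\le\mu^{10}.\label{E}
\end{align}
\end{proposition}

\begin{proof}
Consider the discs $B$ of the steps $k\le K$ as subsets of the plane. With the heat
semigroup of $\R^2$, define
$$
\Y_B(t)=\mu\int_0^t\gamma_B(s)\,e^{\mu(t-s)\Delta}\Delta\D_B\,ds.
$$
Then $(\partial_t-\mu\Delta)(\gamma_B\D_B+\Y_B)=\gamma_B'\D_B$. Like $\D_B$, the field
$\Y_B$ is a radial function times $(\x-\cc)^\perp$. We call such fields \emph{circular}.
They are divergence-free.

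Let $3\sigma$ be the smallest of the distances in \eqref{margin} for $k\le K$. Then
$\sigma\gtrsim\ell_K$, and
$$
\sigma^2/\mu\gtrsim q^{20}.
$$
Choose a smooth radial cutoff $0\le\zeta_B\le1$ that equals $1$ within distance $\sigma$ of
$\supp\Delta\D_B$, vanishes beyond distance $2\sigma$, and satisfies
$|\nabla^j\zeta_B|\le C\sigma^{-j}$ for $j=1,2$. Set
$$
\Y=\sum_B\zeta_B\Y_B,\qquad\W_B=\gamma_B\D_B+\zeta_B\Y_B,\qquad
\W=\sum_B\W_B=\V+\Y.
$$
The cutoff $\zeta_B$ is supported in $B\setminus B^\circ$. Every later disc that overlaps
$B$ lies in $B^\circ$. So the cutoffs have disjoint supports. We have
$\|\nabla^j\Y_B\|_\infty\le\mu\|\nabla^j\Delta\D_B\|_\infty$, and \eqref{Dbd} gives
$$
\|\Y_B\|_\infty\lesssim\mu q_k^m/\ell_k\approx\mu/\ell_{k+m},\qquad
\|\nabla(\zeta_B\Y_B)\|_\infty\lesssim\mu q^m/\ell_K^2\lesssim q^{-8}.
$$
Since $\Y_B$ vanishes before the twist of $B$ starts, \eqref{Y1} and \eqref{Y2} follow.

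\emph{At each time, the fields $\W_B$ have disjoint supports.} Indeed, if a later disc $B'$
lies in $B^\circ$, then $\W_{B'}$ is zero until the twist of $B$ is over. After that time,
$\W_B=\zeta_B\Y_B$ vanishes near $B^\circ$. Each $\W_B$ is circular, so
$\W_B\cdot\nabla\W_B$ is the gradient of a radial function supported in $B$. Hence
$\W\cdot\nabla\W$ is a gradient on $\T^2$. Since $\zeta_B\Delta\D_B=\Delta\D_B$, the field
$\W$ solves the Navier-Stokes equations on $[0,t_*]\times\T^2$ with the force
$$
\F=\g-\mu\sum_B\big(2\nabla\zeta_B\cdot\nabla\Y_B+\Y_B\Delta\zeta_B\big).
$$

The terms of the last sum are supported at distance at least $\sigma$ from
$\supp\Delta\D_B$. For $t-s\le1$, the kernel of $e^{\mu(t-s)\Delta}$ has mass at most
$e^{-\sigma^2/(4\mu)}$ outside the disc of radius $\sigma$. Therefore,
$$
\|\F-\g\|_\infty\le\mu^{-C}e^{-\sigma^2/(4\mu)}\le\exp(-q^{19}).
$$
On the other hand,
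$$
\int_0^{t_*}\|\nabla\W\|_\infty\,dt\lesssim1+\sum_{k\le K}q_k^m\lesssim q^{12}.
$$
Apply \eqref{rel} and Gronwall's inequality to $\E=\vv-\W$. The left side of \eqref{E} is
then at most $\mu^{-1}\exp(q^{13}-q^{19})$, which is less than $\mu^{10}$.
\end{proof}

After the time $t_*$ we no longer follow the flow in detail. We show only that it is
small, and that viscosity suppresses all further steps in the square of step $J$. Let
$U_i$ be the $\frac1{10}$-neighborhood of $Q_i$.

\begin{proposition}\label{prop:late}
We have $\|\vv(t)\|_2\le q^C\sqrt\mu$ for $t\in[t_*,3]$. If $i\equiv J$, then
\begin{equation}\label{local}
\int_{t_*}^3\int_{U_i}|\nabla\vv|^2\,d\x\,dt\lesssim q^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Since $\V(t_*)=0$, Proposition \ref{prop:early} gives
$\|\vv(t_*)\|_2\lesssim\mu/\ell_{n+2}\lesssim q^2\sqrt\mu$. By \eqref{Dbd},
\begin{equation}\label{glate}
\|\g(t)\|_\infty\lesssim\tau_K^{-2}q^m\ell_K\le q^C\sqrt\mu\qquad\mbox{for }t\ge t_*.
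\end{equation}
The first assertion now follows from the energy inequality.

Next we bound the vorticity $\omega=\curl\vv$. The maximum principle gives
$$
\|\omega(t_*)\|_\infty\le\int_0^{t_*}\|\curl\g\|_\infty\,dt\le q^C.
$$
For $t\ge t_*$, multiply the vorticity equation by $4\omega^3$ to obtain
$$
\frac{d}{dt}\|\omega\|_4^4+12\mu\int\omega^2|\nabla\omega|^2
\le12\int|\g|\,\omega^2|\nabla\omega|
\le12\mu\int\omega^2|\nabla\omega|^2+\frac3\mu\|\g\|_4^2\|\omega\|_4^2.
$$
With \eqref{glate}, this gives $\|\omega(t)\|_4\le q^C$ on $[t_*,3]$. The
Gagliardo-Nirenberg and Calder\'on-Zygmund inequalities yield
$$
\|\vv\|_\infty\le C\|\vv\|_2^{1/3}\|\omega\|_4^{2/3},\qquad
\|p\|_{3/2}\le C\|\vv\|_3^2,
$$
where $p$ has zero mean; here we used $\nabla\cdot\g=0$. Consequently,
\begin{equation}\label{cubic}
\int\big(|\vv|^3+|p||\vv|\big)\,d\x\le C\|\vv\|_\infty\|\vv\|_2^2\le q^C\mu^{7/6}.
\end{equation}

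Let $i\equiv J$. Choose a smooth function $0\le\chi\le1$, independent of $\mu$, that equals
$1$ on $U_i$ and vanishes on the other squares. The local energy identity reads
\begin{equation}\label{lei}
\frac12\frac{d}{dt}\int\chi|\vv|^2+\mu\int\chi|\nabla\vv|^2
=\frac\mu2\int|\vv|^2\Delta\chi
+\int\Big(\frac{|\vv|^2}2+p\Big)\vv\cdot\nabla\chi+\int\chi\,\g\cdot\vv.
\end{equation}
We have $\chi\g=\nabla^\perp\Psi$, where $\Psi=\sum_{B\subset Q_i}\gamma_B'\Psi_B$ is
supported in $Q_i$. Hence
$$
\Big|\int\chi\,\g\cdot\vv\Big|=\Big|\int\Psi\omega\Big|
\le\frac\mu2\int\chi|\nabla\vv|^2+\frac1\mu\|\Psi\|_2^2.
$$
The first step in $Q_i$ after $t_*$ is step $J+2m=n+11$. By \eqref{Dbd},
$$
\int_{t_*}^3\|\Psi\|_2^2\,dt\lesssim\tau_{n+11}^{-3}\,q^{2m}\,\ell_{n+11}^4
\approx q^{15+24-44}\ell_n^4\lesssim q^{-1}\mu^2.
$$
By \eqref{Y2} with $k=J$ and by \eqref{E},
$$
\int\chi|\vv(t_*)|^2\lesssim\mu^2/\ell_{n-1}^2\lesssim q^{-2}\mu.
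$$
Integrating \eqref{lei} over $[t_*,3]$ and using \eqref{cubic}, we arrive at
$$
\mu\int_{t_*}^3\int\chi|\nabla\vv|^2\lesssim q^{-2}\mu+q^C\mu^2+q^C\mu^{7/6}+q^{-1}\mu.
$$
Since $q=\mu^{-o(1)}$, this proves \eqref{local}.
\end{proof}

\section{Inviscid Limit}

We can now prove the main result.

\begin{theorem}\label{thm:main}
There is a divergence-free force $\f$ on $[0,3]\times\T^3$, independent of $\mu$, with the
following properties. It vanishes for $t\ge2$ and belongs to
$C^\infty([0,3];C^\alpha(\T^3))$ for every $\alpha<1$. For $\uu_0=0$ and every $\mu>0$,
problem \eqref{ns} has exactly one Leray-Hopf solution $\uu^\mu$, and
\begin{align}
&\liminf_{\mu\to0}\ \inf_{2\le t\le3}\|P_{>\mu^{-a}}\,u_3^\mu(t)\|_{L^2(\T^3)}^2\ge\frac12
\qquad\mbox{for every }a<\frac12,\label{main1}\\
&\liminf_{\mu\to0}\ \mu\int_0^2\int_{\T^3}|\nabla\uu^\mu|^2\,d\x\,dt\ge1.\label{main2}
\end{align}
In particular, there is no sequence $\mu_j\to0$ along which $\uu^{\mu_j}$ converges in
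$L^2((0,3)\times\T^3)$, or converges almost everywhere, or satisfies
{\rm Assumption (K41w)}.
\end{theorem}

\begin{proof}
Take the force of Section 3. Its regularity and the uniqueness of $\uu^\mu=(\vv,\theta)$
were proved there. Until the end of the proof, norms are taken on $\T^2$.

\smallskip
{\it 1. Localization.} Fix smooth cutoffs $0\le\chi_i\le1$, equal to $1$ on $Q_i$ and
supported in the $\frac1{20}$-neighborhood of $Q_i$. The function $\varphi_i=\chi_i\theta$
satisfies $|\varphi_i|\le1$ and
$$
\partial_t\varphi_i+\vv\cdot\nabla\varphi_i
=\mu\Delta\varphi_i+\gamma\theta_0\mathbf 1_{Q_i}+F_i,\qquad
F_i=\theta\,\vv\cdot\nabla\chi_i-2\mu\nabla\chi_i\cdot\nabla\theta-\mu\theta\Delta\chi_i.
$$
The fields $\V$ and $\Y$ vanish wherever $\nabla\chi_i\ne0$. Thus \eqref{thetabd},
\eqref{E}, and Proposition \ref{prop:late} give
\begin{equation}\label{Fsmall}
\int_0^3\|F_i\|_2\,dt=o(1).
\end{equation}

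{\it 2. Comparison with the inviscid scalar.} We claim that
\begin{equation}\label{compare}
\|\varphi_i(s_k)-\Theta_i(s_k)\|_2=o(1)\qquad\mbox{for }k\in\{J,K\},\ i\equiv k.
\end{equation}
The difference $z=\varphi_i-\Theta_i$ is bounded by $2$, vanishes at $t=0$, and solves
$$
\partial_tz+\vv\cdot\nabla z=\mu\Delta z+\mu\Delta\Theta_i-(\vv-\V)\cdot\nabla\Theta_i+F_i.
$$
Multiplying by $z$ and using \eqref{Fsmall}, we obtain
$$
\|z(t)\|_2^2\le C\int_0^t\Big(\mu\|\nabla\Theta_i\|_\infty^2
+\|\vv-\V\|_{L^2(Q_i)}\|\nabla\Theta_i\|_\infty\Big)ds+o(1).
$$
Let $j\le K$ and $j\equiv i$. By \eqref{lip}, \eqref{Y2}, and \eqref{E}, the integrand is
$\lesssim\mu/\ell_{j+m}^2+\mu^{10}/\ell_{j+m}$ for $s\le\min(t_{j+2m},t_*)$. The second
term is negligible.
For $k=J$, take $j=J$ and use $\mu/\ell_{n-1}^2\lesssim q^{-2}$.
For $k=K$, the choice $j=K-2m$ shows that the interval $[0,t_K]$ contributes $o(1)$. The
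choice $j=K$ shows that $[t_K,s_K]$ contributes
$$
\lesssim\tau_K\,\mu/\ell_{n+2}^2\lesssim q^{-5}q^4=q^{-1}.
$$
This proves \eqref{compare}.

\smallskip
{\it 3. Dissipation.} Let $i\equiv K$ and $\varphi=\varphi_i$. On the pause $[s_K,t_*]$ we
have $\V=0$, so that $\int_{s_K}^{t_*}\|\nabla\vv\|_1\,dt=o(1)$ by \eqref{Y1} and
\eqref{E}. Lemma \ref{lem:comm}, together with \eqref{mix}, \eqref{Fsmall}, and
\eqref{compare}, gives
$$
\|\eta_{\delta_K}*\varphi(t)\|_2\le\tfrac1{10}+o(1)\qquad\mbox{for }t\in[s_K,t_*].
$$
The pause has length at least $1/(2n^2)$. By \eqref{thetabd}, it contains a time $t'$ with
$\mu\|\nabla\varphi(t')\|_2^2\le Cn^2$. Since $\delta_K\lesssim q^{-1/2}\sqrt\mu$,
$$
\|\varphi(t')\|_2\le\|\eta_{\delta_K}*\varphi(t')\|_2+\delta_K\|\nabla\varphi(t')\|_2
\le\tfrac1{10}+o(1).
$$
On the other hand, $\|\varphi(s_K)\|_2\ge\frac23-o(1)$. The energy identity for $\varphi$
yields
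$$
2\mu\int_{s_K}^{t'}\|\nabla\varphi\|_2^2\,dt\ge\frac49-\frac1{100}-o(1).
$$
Since $\|\nabla\varphi\|_2\le\|\nabla\theta\|_2+C$, we conclude that
$\mu\int_0^2\|\nabla\theta\|_2^2\,dt\ge\frac15$ for all small $\mu$. Integration in $x_3$
contributes a factor $2\pi$, and \eqref{main2} follows.

\smallskip
{\it 4. Oscillation.} Now let $i\equiv J$ and $\varphi=\varphi_i$. On $[s_J,t_*]$ we have
$\V=0$ in $U_i$. Hence \eqref{Y1}, \eqref{E}, and \eqref{local} give
$$
\int_{s_J}^3\|\nabla\vv\|_{L^1(U_i)}\,dt=o(1).
$$
We apply Lemma \ref{lem:comm} on $[s_J,t]$ at two different scales. At the scale
$\delta_J$, it gives
\begin{equation}\label{low}
\|\eta_{\delta_J}*\varphi(t)\|_2\le\tfrac1{10}+o(1)\qquad\mbox{for }t\in[s_J,3].
\end{equation}
The second scale is $\delta=q^{-1/2}\ell_{n-1}$. By \eqref{lip}, \eqref{mix}, and
\eqref{compare},
$$
\|\eta_\delta*\varphi(s_J)\|_2
\ge\|\Theta_i(s_J)\|_2-\delta\|\nabla\Theta_i(s_J)\|_2-o(1)\ge\tfrac23-o(1).
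$$
Moreover, $\mu\|\nabla\eta_\delta*\varphi\|_2^2\le C\mu/\delta^2\lesssim q^{-1}$ at all
times. Therefore,
\begin{equation}\label{high}
\|\varphi(t)\|_2\ge\|\eta_\delta*\varphi(t)\|_2\ge\tfrac23-o(1)
\qquad\mbox{for }t\in[s_J,3].
\end{equation}

Let $\Lambda=\mu^{-a}$ with $0<a<1/2$. Since $\delta_J\lesssim q^{5/2}\sqrt\mu$, we have
$\delta_J\Lambda\to0$. Write $\varphi=\chi_i(\theta-P_{>\Lambda}\theta)+\chi_iP_{>\Lambda}\theta$.
The gradient of the first term has $L^2$ norm at most $C\Lambda$. By \eqref{low} and
\eqref{high},
$$
\frac{17}{30}-o(1)\le\|\varphi-\eta_{\delta_J}*\varphi\|_2
\le C\delta_J\Lambda+2\|P_{>\Lambda}\theta\|_2,
$$
uniformly for $t\in[2,3]$. Since $2\pi(17/60)^2>1/2$, this proves \eqref{main1}; the case
$a\le0$ follows by monotonicity.

Estimate \eqref{main1} rules out convergence of $u_3^{\mu_j}$ in $L^2$ and rules out
Assumption (K41w). Since $|u_3^\mu|\le1$, it also rules out convergence almost everywhere.
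\end{proof}

\begin{remark}
The threshold $1/2$ in \eqref{main1} is optimal, because the energy inequality gives
$\int\|P_{>N}\uu^\mu\|_2^2\,dt\le C/(\mu N^2)$. The range $\alpha<1$ is optimal among flows
of the form \eqref{planar}. If $\g\in L^1_tW^{1,\infty}_\x$, then the planar vorticity is
bounded uniformly in $\mu$, and the DiPerna-Lions theory gives strong convergence without
anomalous dissipation; see \cite{DL,NSW}.
\end{remark}

\section{A Weak Limit That Does Not Solve the Euler Equations}

In the preceding example, $\vv\to\V$ strongly and $u_3^2$ does not depend on $x_3$. So the
weak limits still solve the Euler equations. In this section we show that even this
can fail. We first turn the vertical velocity into a rapidly oscillating shear flow. Then
we apply a smooth force that depends on $x_3$, which reproduces the example of
DiPerna-Majda \cite{DM} without oscillations in the data.

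We refine the scalar by pairs of shears, an idea that goes back to Depauw \cite{Depauw}
and was developed in \cite{CCS}; sawtooth profiles appear in \cite{EL,Li}. The inductive
choice of the viscosities, which makes the later stages invisible, is similar to that of
Huysmans-Titi \cite{HT}. Below, $J_0$ and $J_1$ are the Bessel functions.

\begin{theorem}\label{thm:weak}
There are a bounded divergence-free force $\f$ on $[0,3]\times\T^3$, independent of $\mu$
and continuous for $t\ge1$, and a sequence of viscosities tending to zero, with the
following property. Along this sequence, any Leray-Hopf solutions of \eqref{ns} with
$\uu_0=0$ converge weakly in $L^2((0,3)\times\T^3)$ to a field $\uu$ that does not solve
the Euler equations with force $\f$, for any pressure. For $2<t<3$,
\begin{equation}\label{limit}
\f=\gamma(t-2)\sin x_3\,\ee_2,\qquad
\uu=\Big(\int_2^t\gamma(s-2)J_0(t-s)\,ds\Big)\sin x_3\,\ee_2.
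\end{equation}
\end{theorem}

\begin{proof}
Only $\gamma$ is kept from the notation of Sections 3--6.

\smallskip
{\it 1. The force.} We shall choose integers $\lambda_k\ge8^k$, with $\lambda_0=1$, and
numbers $0<\e_k\le4^{-k}$. Let $z_k$ be smooth, odd, and $2\pi$-periodic, with
$|z_k|\le\pi$ and $z_k(s)=s$ for $|s|\le\pi(1-\e_k)$. On $\T^2$, let
$$
S_k=\sin(\lambda_kx_1)\ \mbox{ for even }k,\qquad S_k=\sin(\lambda_kx_2)\ \mbox{ for odd }k.
$$
For $k\ge1$, let $x_a$ be the variable of $S_{k-1}$ and $x_b$ that of $S_k$. Stage $k$
consists of the two shear fields
$$
-\lambda_{k-1}^{-1}z_k(\lambda_kx_b)\,\ee_a,\qquad
\lambda_k^{-1}z_k(\lambda_{k-1}x_a)\,\ee_b.
$$
Let $X_k$ be the area-preserving map obtained by applying their time-one flows in this
order. Outside a set of area $C\e_k$, the image $\x'=X_k(\x)$ satisfies, modulo $2\pi$,
$$
\lambda_{k-1}x_a'\equiv\lambda_{k-1}x_a-\lambda_kx_b,\qquad
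\lambda_kx_b'\equiv\lambda_kx_b+\lambda_{k-1}x_a'\equiv\lambda_{k-1}x_a.
$$
There $S_k\circ X_k=S_{k-1}$. Hence the smooth functions
$\theta^k=S_k\circ X_k\circ\dots\circ X_1$ satisfy
$\|\theta^k-\theta^{k-1}\|_2\le C\e_k^{1/2}$. They converge in $L^2$ to some
$\theta^\infty$ with $|\theta^\infty|\le1$.

Let $\V$ carry out the two shears of stage $k$ on the two halves of the interval
$[2-2^{1-k},2-2^{-k}]$, with rescaled copies of $\gamma$ as time profiles. Let $\V=0$ for
$t\notin(1,2)$. The first shear has zero mean and frequency $\lambda_k$, and the second has
amplitude at most $\pi/\lambda_k$. So, during stage $k$,
\begin{equation}\label{stage}
\|\partial_t\V\|_\infty\le C4^k/\lambda_{k-1},\qquad
\|\partial_t\V\|_{H^{-1}}\le C4^k/\lambda_k.
\end{equation}
The force
$$
\f=\big(\partial_t\V,\ \gamma(t)\theta^\infty\big)+\gamma(t-2)\sin x_3\,\ee_2
$$
is therefore bounded and divergence-free, and it is continuous for $t\ge1$.

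\smallskip
{\it 2. Smooth Euler solutions.} Let $k\ge2$ be even, and let $\V_k$ consist of the first
$k$ stages of $\V$. Solve
$\partial_t\Theta_k+\V_k\cdot\nabla\Theta_k=\gamma(t)\theta^k$ with $\Theta_k(0)=0$. Then
$\Theta_k=\sin(\lambda_kx_1)$ for $t\ge2-2^{-k}$. Put
$$
y_k=\int_0^t\gamma(s-2)\sin\big(x_3-(t-s)\sin(\lambda_kx_1)\big)\,ds,\qquad
\U_k=(\V_k,\Theta_k)+y_k\ee_2.
$$
For $t\le2$, we have $y_k=0$ and $\V_k\cdot\nabla\V_k=0$. For $t\ge2$, we have $\V_k=0$ and
$$
\partial_ty_k+\sin(\lambda_kx_1)\,\partial_3y_k=\gamma(t-2)\sin x_3.
$$
Thus $\U_k$ is a smooth solution of the Euler equations, with zero pressure and with the
force $\F_k$ obtained from $\f$ by replacing $(\V,\theta^\infty)$ with $(\V_k,\theta^k)$.
By \eqref{stage},
$$
\|\f-\F_k\|_{L^2(0,3;H^{-1})}\le C\sum_{j>k}d_j,\qquad d_j=\e_j^{1/2}+4^j/\lambda_j.
$$

{\it 3. Choice of the parameters.} The field $\U_k$ solves \eqref{ns} with the force
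$\F_k-\mu\Delta\U_k$. For $\mu\le1$, inequality \eqref{rel}, Young's inequality, and
Gronwall's inequality show that every Leray-Hopf solution with force $\f$ satisfies
$$
\sup_{t\le3}\|\uu^\mu(t)-\U_k(t)\|_2^2
\le C_k\Big(\mu+\frac1\mu\Big(\sum_{j>k}d_j\Big)^2\Big).
$$
The constant $C_k\ge1$ depends only on the first $k$ stages. Once these stages are fixed,
put $\mu_k=1/(kC_k)$, and require that $d_j\le2^{-j}\mu_k$ for all $j>k$. Each pair
$(\lambda_j,\e_j)$ is then subject to finitely many conditions, which hold when $\lambda_j$
is large and $\e_j$ is small. With this choice,
$$
\sup_{t\le3}\|\uu^{\mu_k}(t)-\U_k(t)\|_2^2\le2/k\qquad\mbox{for even }k.
$$

{\it 4. The limit.} The fields $\U_k$ are uniformly bounded. For each $t<2$, they converge
in $L^2$, since $\theta^k\to\theta^\infty$ and $\V_k=\V$ on $[0,t]$ for large $k$. For
$t>2$, they converge weakly to their average over the fast variable $\lambda_kx_1$. Since
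$$
\frac1{2\pi}\int_0^{2\pi}\sin(x_3-\tau\sin\xi)\,d\xi=J_0(\tau)\sin x_3,
$$
this average is the field $\uu$ in \eqref{limit}. It satisfies
$\nabla\cdot(\uu\otimes\uu)=0$. As $J_0(0)=1$ and $J_0'=-J_1$,
$$
\partial_t\uu+\nabla\cdot(\uu\otimes\uu)-\f
=-\Big(\int_2^t\gamma(s-2)J_1(t-s)\,ds\Big)\sin x_3\,\ee_2.
$$
Since $J_1>0$ on $(0,1]$, the right side is nonzero for $t$ near $3$. Its curl is then
nonzero as well, so it is not a gradient.
\end{proof}

\section{Implications and Open Problems}

In the framework of \cite{CG}, the velocity converges in norm, and Young measures are
needed only for passive scalars. Theorem \ref{thm:main} shows that, for a general H\"older
continuous force, they are needed for the velocity too. A computation that resolves these
flows at higher and higher Reynolds numbers cannot converge in $L^2$, although each viscous
problem has a unique solution. Theorem \ref{thm:weak} shows in addition that the Reynolds
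stress of the limit can drive the mean flow. In both examples the nonlinearity is
essential, since the Stokes equations with a fixed force in $L^2_{t,\x}$ have a strong
inviscid limit.

Two questions remain. The first is whether \eqref{osc} or \eqref{diss} can hold for a fixed
$\uu_0\in L^2$ when $\f$ is zero or smooth. Our construction uses the force to switch each
twist on and off, and it does not apply to this case. Nor do our results bear on the
validity of Kolmogorov's law for flows forced only at large scales. The second question
concerns Theorem \ref{thm:weak}, which we have proved only along one sequence of
viscosities. We do not know whether there is a fixed force for which no weak inviscid limit
solves the Euler equations.

\end{document}
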